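\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\C{\mathbb{C}}\def\F{\mathbb{F}}\def\E{\mathbb{E}}
\def\U{\mathrm{U}}\def\SU{\mathrm{SU}}\def\Sp{\mathrm{Sp}}\def\Cl{\mathrm{Cl}}
\def\L{\mathcal{L}}\def\En{\mathcal{E}}\def\W{\mathbf{W}}\def\sw{\mathbb{S}}
\def\cut{\mathrm{cut}}\def\Cas{\mathrm{Cas}}\def\End{\mathrm{End}}\def\Hom{\mathrm{Hom}}
\def\Sym{\mathrm{Sym}}\def\diag{\mathrm{diag}}\def\lmin{\lambda_{\min}}
\def\rtwo{\rho_{(2,0,\ldots,0,-2)}}\def\rone{\rho_{(1,1,0,\ldots,0,-1,-1)}}

\title{Aldous-type Spectral Gaps for Random Quantum Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}
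\begin{document}
\maketitle

\begin{abstract}
Aldous' spectral gap theorem locates the gap of a random walk generated by transpositions in one small representation of the symmetric group, whatever the weights. Alon and Puder conjectured an analog in $\U(n)$, and asked whether the phenomenon extends to random quantum circuits and to matrix groups over finite fields.

We prove that it does in large rank. Fix $b$, let $n$ be large, and put arbitrary non-negative weights on the sets of at most $b$ out of $n$ qubits. The walk on $\U(2^n)$ that applies Haar-random gates to these sets has the same spectral gap as a Markov chain with $2^n-1$ states, and the gap is attained in the representation of highest weight $(2,0,\ldots,0,-2)$. Thus, on every such architecture, the $k$-th moment operator has the same gap for all $k\ge2$. The main step is a theorem of the same kind in $\Sp_{2n}(\F_q)$, where the gap is attained in the action on vectors.
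\end{abstract}

\section{Introduction}

The spectral gap conjecture of Aldous, now a theorem of Caputo, Liggett and Richthammer \cite{CLR}, concerns a random walk on $\Sym(n)$ driven by arbitrarily weighted transpositions. It says that the gap can be read off the $n$-dimensional permutation representation. Alon and Puder \cite{AP} proposed a counterpart in $\U(n)$, with Haar-random elements of coordinate subgroups in place of transpositions, and proved it for two families of weights. Their paper ends by asking how far the phenomenon reaches. One question concerns random quantum circuits, in which a small Haar-random unitary is embedded diagonally in a large unitary group. Another concerns matrix groups over finite fields.

The question about circuits has its own history. The gap of the $k$-th moment operator of a random circuit controls its convergence to a unitary $k$-design \cite{BHH}. For $k=2$ it is the gap of a classical Markov chain. Simulations by Hunter-Jones, reported in \cite{CHH}, suggest that higher moments contain no slower mode.

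We prove this for all weights, provided the number of qubits is large in terms of the size of the gates (Theorem \ref{thm:U}). We also prove the corresponding statement in the finite symplectic groups (Theorem \ref{thm:Sp}). The conjecture of \cite{AP} about coordinate subgroups of $\U(n)$ concerns a different walk and is not addressed here.

\subsection{Hypergraph measures on $\U(2^n)$}

A weighted hypergraph $\Gamma=([n],w)$ assigns a weight $w_B\ge0$ to every non-empty $B\subseteq[n]$. It has \textbf{rank at most $b$} if $w_B=0$ whenever $|B|>b$. Throughout, $b\ge2$.

Put $N=2^n$, and let $\U(N)$ act on $(\C^2)^{\otimes n}$. The unitaries that act only on the tensor factors in $B$ form a subgroup $\U_B\cong\U(2^{|B|})$. The random circuit on $\Gamma$ multiplies by a Haar-random element of $\U_B$ at rate $w_B$. Its Laplacian in a unitary representation $\rho$ is
\[
\L(\Gamma,\rho)=\sum_B w_B\,(I-\hat P_B),
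\]
where $\hat P_B$ is the projection onto the $\U_B$-fixed vectors. As in \cite{AP}, $\lmin(\Gamma,\rho)$ is its smallest eigenvalue, and $\lmin^*(\Gamma,\rho)$ is its smallest eigenvalue on the orthogonal complement of the $\U(N)$-fixed vectors. By the Peter--Weyl theorem, the spectral gap of the walk is the infimum of $\lmin(\Gamma,\rho)$ over the non-trivial irreducible representations (\textbf{irreps}).

We write $\rho_\mu$ for the irrep with highest weight $\mu\in\mathbb Z^N$. It is \textbf{balanced} if $\sum\mu_i=0$, and its \textbf{degree} is then the sum of the positive entries of $\mu$. The representation $R_{k,k}\colon A\mapsto A^{\otimes k}\otimes\overline A^{\otimes k}$ contains exactly the balanced irreps of degree at most $k$.

\subsection{An Aldous phenomenon in $\U(2^n)$}

\begin{theorem}\label{thm:U}
For every $b$ there are $n_0$ and $c>0$ such that, for every $n\ge n_0$ and every weighted hypergraph $\Gamma=([n],w)$ of rank at most $b$,
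\[
\min_{\rho\ne\mathrm{triv}}\lmin(\Gamma,\rho)=\lmin(\Gamma,\rtwo),
\]
where $\rho$ ranges over the irreps of $\U(2^n)$. Moreover, every non-trivial irrep $\rho$ other than $\rtwo$ and $\rone$ satisfies
\[
\lmin(\Gamma,\rho)\ge(1+c)\,\lmin(\Gamma,\rtwo).
\]
\end{theorem}

The threshold $n_0$ depends neither on the weights nor on the representation. Hence:

\begin{cor}\label{cor:moments}
For $n$ and $\Gamma$ as above, $\lmin^*(\Gamma,R_{k,k})=\lmin^*(\Gamma,R_{2,2})$ for every $k\ge2$.
\end{cor}

\begin{remark}
Some lower bound on $n$ is necessary. On the path with three vertices and unit weights, the gap in $R_{2,2}$ is $3/5$ \cite{HH}, whereas the gap of the walk is at most $1/2$ \cite{DF}.
\end{remark}

\subsection{The support process}

The gap in Theorem \ref{thm:U} is that of a finite Markov chain. Let $q$ be a prime power.

\begin{defn}
The states of the \textbf{support process} on $\Gamma$ are the non-empty sets $S\subseteq[n]$. Each $B$ that meets $S$ acts at rate $w_B$, replacing $S\cap B$ by a non-empty set $A\subseteq B$ chosen with probability $(q^2-1)^{|A|}/(q^{2|B|}-1)$. We denote the spectral gap of this reversible chain by $\gamma_q(\Gamma)$.
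\end{defn}

For $q=2$ this is the familiar evolution of the support of a Pauli string \cite{ODP,HL}.

\begin{prop}\label{prop:second}
If $\Gamma$ has rank at most $b$ and $n>b$, then
\[
\lmin^*(\Gamma,R_{2,2})=\lmin(\Gamma,\rtwo)=\gamma_2(\Gamma).
\]
\end{prop}

So, for large $n$, every computation of a second-moment gap determines the gap on the whole group. For instance, the path with unit weights has $\gamma_2=1-\frac45\cos\frac\pi n$ \cite{Zn,DF}.

\subsection{An Aldous phenomenon in $\Sp_{2n}(\F_q)$}

Let $V=\bigoplus_{x\in[n]}V_x$ be an orthogonal sum of symplectic planes over $\F_q$, and put $V_B=\bigoplus_{x\in B}V_x$. Let $G=\Sp(V)$ and $G_B=\Sp(V_B)\le G$. For a representation $\rho$ of $G$ we put $\L(\Gamma,\rho)=\sum_Bw_B(I-P_B)$, where $P_B$ is the projection onto the $G_B$-fixed vectors. An irrep of $G$ is \textbf{small} if it occurs in the permutation representation $\ell^2(V)$.

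\begin{theorem}\label{thm:Sp}
For every $q$ and $b$ there is $n_0$ such that, for every $n\ge n_0$ and every $\Gamma=([n],w)$ of rank at most $b$, each irrep $\rho$ of $\Sp_{2n}(\F_q)$ that is not small satisfies
\[
\lmin(\Gamma,\rho)\ge\Big(1+\frac{q^{-2b}}{32(q+1)}\Big)\gamma_q(\Gamma).
\]
Consequently, the walk on $\Sp_{2n}(\F_q)$ and the induced walk on $V\setminus\{0\}$ have the same spectral gap, namely $\gamma_q(\Gamma)$.
\end{theorem}

For $q=2$, together with Lemmas \ref{lem:local} and \ref{lem:gamma}, this determines the gap of the circuit on $\Gamma$ with uniformly random Clifford gates.

\subsection{Outline and notation}

\subsubsection*{Outline of the paper}
Section \ref{sec:prelim} collects preliminaries. In \S\ref{sec:subspace} we attach a random subspace $\W\le V$ to any vector that is fixed by $G_T$ for some set $T$ of sites. If $T$ is large and the representation is not small, then $\dim\W\ge2$ with high probability. In \S\ref{sec:contract} we show that a low-energy vector can be made $G_T$-fixed at little cost, however uneven the weights are.

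Section \ref{sec:Sp} proves Theorem \ref{thm:Sp}. The law of a random non-zero vector of $\W$ gives a test function on $V$. A transvection fixes a definite fraction of the non-zero vectors in any subspace of dimension at least $2$, so the test function has less energy than the original vector by a definite factor. This gain pays for all the errors.

Section \ref{sec:U} proves Theorem \ref{thm:U}. A slow mode of the Haar circuit is also slow for the Clifford circuit, so it lies close to the small Clifford components. We show that this forces the irrep to have degree at most $2$.

\subsubsection*{Notation}
Representations are unitary and finite-dimensional. For a compact group $H$, the projection onto the $H$-fixed vectors is $P_H$, and $Q_H=I-P_H$. We put $Q_B=I-P_B$, $\hat Q_B=I-\hat P_B$, and write $x$ for $\{x\}$ in subscripts. The \textbf{energy} of a vector in a representation of $G$ is $\En(f)=\sum_Bw_B\|Q_Bf\|^2$. We let $\cut(S)$ be the total weight of the sets $B$ that meet both $S$ and $S^c$, and $\phi(\Gamma)=\min_x\sum_{B\ni x}w_B$. The letter $C$ denotes constants that depend only on $q$.

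\subsection{Related works}

\paragraph{Aldous-type phenomena.} See \cite{AP} for an account of earlier generalizations of \cite{CLR}, and \cite{LP,CQS} for later work on wreath products and on stochastic exchange models.

\paragraph{Quantum circuits.} Brown and Viola \cite{BV} studied the all-to-all gap to leading order in $1/n$ for fixed $k$. Lower bounds on gaps appear in \cite{BHH,HH,Haf,CHH} and, for general graphs, in \cite{MH}. Baer and Haah \cite{BH} proved constant gaps, uniform over all representations, for brickwork circuits and for random Pauli rotations. The latter result (Theorem \ref{thm:BH} below) is the only non-classical input to our proofs. The comparison of Haar gates with Clifford gates is used in \cite{Haf,CHH,BH}.

The closest exact results that we cite are those of Dong and Fan \cite{DF}. They determine the gap of Clifford circuits on the path, and of real Clifford circuits on the complete graph for $n\ge144$. They list the exact gap for Haar gates as open, even on the complete graph.

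\paragraph{Methods.} Passing from a representation to the spectral measure of a unipotent subgroup is the classical mechanism behind relative property (T); see \cite{Sha,Kas}. The dimension of $\W$ is a relative of Howe's rank \cite{GH}. Lemma \ref{lem:class} is a weak character bound of the type proved in \cite{Glu}. Lemma \ref{lem:graph} uses the strong components of Bencz\'ur and Karger \cite{BK}.

\section{Preliminaries}\label{sec:prelim}

We will repeatedly use the relations
\begin{equation}\label{eq:disp}
\|Q_Hf\|^2=\tfrac12\,\E_{h\in H}\|hf-f\|^2,\qquad \|hf-f\|\le2\|Q_Hf\|\quad(h\in H),
\end{equation}
and the inequality $\|hh'f-f\|\le\|hf-f\|+\|h'f-f\|$.

\subsection{Local vectors and the second moment}

A vector is \textbf{local} if it is fixed by all the one-site groups: the $\U_x$ in the unitary case, the $G_x$ in the symplectic case. These groups play the role of the torus in \cite[\S3]{AP}, from which the next argument is taken.

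\begin{lemma}\label{lem:local}
The space of local vectors is invariant under $\L(\Gamma,\rho)$, and $\L(\Gamma,\rho)\ge\phi(\Gamma)$ on its orthogonal complement.
\end{lemma}
\begin{proof}
The projections $P_x$ commute with each other and with every $P_B$. On $\ker P_x$ we have $P_B=0$ for all $B\ni x$. The same holds for the $\hat P_x$.
\end{proof}

\begin{lemma}\label{lem:gamma}
Let $\Gamma$ have rank at most $b<n$. Then $\gamma_q(\Gamma)\le\frac43\cut(S)$ for all $\emptyset\ne S\subsetneq[n]$, and $\phi(\Gamma)\ge(1+q^{-2b})\gamma_q(\Gamma)$. The gap of the Laplacian on $\ell^2(V\setminus\{0\})$ is $\gamma_q(\Gamma)$.
\end{lemma}
\begin{proof}
The group $G_B$ is transitive on $V_B\setminus\{0\}$. So the local functions on $V\setminus\{0\}$ are the functions of the support, and on them $\L$ is the Laplacian of the support process.

Let $g$ be the indicator of $V_S\setminus\{0\}$. This set has density at most $1/4$, and $Q_Bg=0$ unless $B$ meets both $S$ and $S^c$. This gives the first bound. Next let $S=\{x\}$ and $\alpha=(q^2-1)/(q^{2b}-1)$. The density is now at most $\alpha/4$, and $\|P_Bg\|^2\ge\alpha\|g\|^2$ for $B\ni x$ with $|B|\le b$. Hence $(1-\alpha/4)\gamma_q\le(1-\alpha)\phi$, which gives the second bound. The last assertion follows from Lemma \ref{lem:local}.
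\end{proof}

For $q=2$ we identify $V$ with the set of Pauli strings $\sigma_v$ modulo phases. The symplectic form then records commutation.

\begin{proof}[Proof of Proposition \ref{prop:second}]
Realize $R_{2,2}$ on $\End(\C^N\otimes\C^N)$. By Schur--Weyl duality, one basis of the local vectors consists of the operators $\sw_S$, $S\subseteq[n]$, which swap the two copies of the qubits in $S$. Another consists of the sums of $\sigma_v\otimes\sigma_v$ over all $v$ with a given support. The projection $\hat P_B$ averages $\sigma_v\otimes\sigma_v$ over the $G_B$-orbit of $v$. By Lemmas \ref{lem:local} and \ref{lem:gamma}, it follows that $\lmin^*(\Gamma,R_{2,2})=\gamma_2(\Gamma)$.

The $\sw_S$ commute with $\sw_{[n]}$, so they lie in $\End(\Sym^2\C^N)\oplus\End(\wedge^2\C^N)$. Each summand contains the trivial irrep, the adjoint irrep, and one more irrep, namely $\rtwo$ and $\rone$ respectively. The adjoint irrep has no non-zero local vector. Therefore:
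\begin{equation}\label{eq:two}
\begin{gathered}
\text{the only non-trivial irreps in $R_{2,2}$ with non-zero local vectors}\\
\text{are }\rtwo\text{ and }\rone.
\end{gathered}
\end{equation}
With $D=2^{|B|}$ and $d=2^{|S\cap B|}$, a comparison of traces gives
\[
\hat P_B\sw_S=\frac{Dd-D/d}{D^2-1}\,\sw_{S\cup B}+\frac{D^2/d-d}{D^2-1}\,\sw_{S\setminus B}.
\]
Thus, modulo the invariant vectors $\sw_\emptyset$ and $\sw_{[n]}$, the operator $\sum w_B\hat P_B$ is a non-negative matrix. It commutes with $S\mapsto S^c$, which is multiplication by $\sw_{[n]}$. By the Perron--Frobenius theorem, its top eigenvalue has an eigenvector fixed by this involution. So the gap is attained in $\End(\Sym^2\C^N)$, and hence in $\rtwo$.
\end{proof}

\subsection{Transvections}

Let $\omega$ be the symplectic form on $V$, and fix a non-trivial additive character $\psi$ of $\F_q$. For $v\in V$, $a\in\F_q$, and $z,u\in V$ with $\omega(z,u)=0$, define elements of $G$ by
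\[
\tau_{v,a}(y)=y+a\,\omega(y,v)v,\qquad E_{z,u}(y)=y+\omega(y,z)u+\omega(y,u)z.
\]
The $\tau_{v,a}$ are the transvections, and
\begin{equation}\label{eq:tau}
\tau_{z+u,a}=\tau_{z,a}\,\tau_{u,a}\,E_{z,au}.
\end{equation}
For $W\le V$ with $\dim W\le1$, let $K_W\le G$ be the pointwise stabilizer of $W$, so $K_0=G$. By Frobenius reciprocity, an irrep is small if and only if it has a non-zero vector fixed by some $K_W$.

\begin{lemma}\label{lem:class}
If $\dim W\le1$, then every vector $f$ in a representation of $K_W$ satisfies
\[
\|Q_{K_W}f\|\le2\max_{v\in W^\perp,\ a\in\F_q}\|\tau_{v,a}f-f\|.
\]
\end{lemma}
\begin{proof}
For a Lagrangian $\Lambda\supseteq W$, let $H_\Lambda$ be the group generated by the $\tau_{v,a}$ with $v\in\Lambda$. It is the additive group of an $\F_q$-vector space, in which $\tau_{v,a}$ is the vector $a\,v\otimes v$. A non-trivial character of $H_\Lambda$ therefore has the form $\tau_{v,a}\mapsto\psi(a\,\mathsf q(v))$, for a quadratic form $\mathsf q$ that is not identically zero. Such a form is non-zero on at least a quarter of $\Lambda$. So the average of the character over $(v,a)\in\Lambda\times\F_q$ lies in $[0,3/4]$.

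The groups $H_\Lambda$ are conjugate in $K_W$, by Witt's theorem. If $\Lambda\cap\Lambda'=W$, then $H_\Lambda$ and $H_{\Lambda'}$ generate $K_W$: they generate its unipotent radical, and map onto opposite Siegel radicals in $\Sp(W^\perp/W)$. In a non-trivial irrep of $K_W$, their fixed spaces thus have equal dimension and zero intersection. Each has at most half the total dimension.

Let $\mathcal Z$ be the average of $\tau_{v,a}$ over uniformly random $\Lambda\supseteq W$, $v\in\Lambda$ and $a\in\F_q$. This operator is central. On a non-trivial irrep it equals its normalized trace, which is at most $7/8$ by the above. Hence
\[
\tfrac18\|Q_{K_W}f\|^2\le\langle f,(I-\mathcal Z)f\rangle=\tfrac12\E\|\tau_{v,a}f-f\|^2.\qedhere
\]
\end{proof}

\section{The random subspace of a $G_T$-fixed vector}\label{sec:subspace}

Fix a non-empty $T\subseteq[n]$, put $t=|T|$, and let $Z\le V_T$ be isotropic. Let $N_Z$ be the group generated by the $E_{z,u}$ with $z\in Z$ and $u\in V_{T^c}$. Its elements fix $Z$ pointwise. The map $h\mapsto(h-I)|_{V_{T^c}}$ is a homomorphism from $N_Z$ onto the additive group $\Hom(V_{T^c},Z)$, with kernel $N_Z\cap G_T$. So, in any representation of $G$, the space of vectors fixed by this kernel is an orthogonal sum of eigenspaces of $N_Z$. In particular, a $G_T$-fixed vector $f$ decomposes orthogonally as
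\[
f=\sum_{\xi\in\Hom(Z,V_{T^c})}f_\xi,\qquad E_{z,u}f_\xi=\psi(\omega(\xi z,u))f_\xi .
\]
When $\|f\|=1$ we regard $\|f_\xi\|^2$ as the law of a random map $\xi$, and put $\W=\xi Z$. For $A\subseteq T^c$, the projection of $\W$ to $V_A$ is $\W_A$. We write $f[\cdots]$ for the sum of the $f_\xi$ over all $\xi$ satisfying the condition in brackets, and $f_W=f_W^Z=f[\W=W]$.

The following facts are immediate from $hE_{z,u}h^{-1}=E_{hz,hu}$.
\begin{itemize}
\item[(a)] For $h\in G_{T^c}$ we have $(hf)_{h\xi}=hf_\xi$.
\item[(b)] For $h\in G_T$ we have $hf_W^Z=f_W^{hZ}$. Every element of $\mathrm{GL}(Z)$ is induced by $G_T$, so given $\W=W$, the map $\xi$ is a uniformly random surjection $Z\to W$. Replacing $Z$ by a subspace amounts to restricting $\xi$.
\item[(c)] For $A\subseteq T^c$, the vector $f[\W_A=0]$ is the projection of $f$ onto the vectors fixed by all $E_{z,u}$ with $z\in Z$ and $u\in V_A$. These elements lie in $G_{T\cup A}$, so
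\[
\|f[\W_A\ne0]\|\le\|Q_{T\cup A}f\|,\qquad P_{T\cup A}\,f[\W_A=0]=P_{T\cup A}f.
\]
\end{itemize}

\begin{lemma}\label{lem:kazhdan}
Let $W\le V_{T^c}$ with $\dim W\le1$, and let $0\ne z\in V_T$. If $f$ is fixed by $E_{z,u}$ for every $u\in V_{T^c}\cap W^\perp$, then $\|Q_{K_W}f\|\le24\|Q_Tf\|$.
\end{lemma}
\begin{proof}
Put $\delta=\|Q_Tf\|$. Elements of $G_T$ move $f$ by at most $2\delta$. By conjugation, $E_{z',u}$ moves $f$ by at most $4\delta$ for all $z'\in V_T$ and $u\in V_{T^c}\cap W^\perp$.

Write $v\in W^\perp$ as $v_1+u$, with $v_1\in V_T$ and $u\in V_{T^c}\cap W^\perp$. If $v_1\ne0$, choose $z'\in V_T$ with $\omega(v_1,z')=1$. Then $\tau_{v,a}=E_{z',u}\tau_{v_1,a}E_{z',u}^{-1}$ moves $f$ by at most $10\delta$. If $v_1=0$, then \eqref{eq:tau} gives the bound $12\delta$. Now apply Lemma \ref{lem:class}.
\end{proof}

\begin{prop}\label{prop:rank}
Let $Z$ be a Lagrangian of $V_T$, and let $f$ be $G_T$-fixed. Then
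\[
\sum_{\dim W\le1}\|Q_{K_W}f_W\|^2\le\varepsilon_t\|f\|^2,\qquad\text{where }\varepsilon_t=Cq^{-t/2}.
\]
In particular, $\|f[\dim\W\le1]\|^2\le\varepsilon_t\|f\|^2$ in every irrep that is not small.
\end{prop}
\begin{proof}
Assume $\|f\|=1$, and let $Z'\le Z$ have dimension at least $s=\lfloor t/2\rfloor$. A uniformly random non-zero functional on $Z$ vanishes on $Z'$ with probability at most $q^{-s}$. So by (b), given $\dim\xi Z=1$, we have $\xi Z'=0$ with probability at most $q^{-s}$.

Given $\xi Z=W$ with $\dim W\ge2$, compose $\xi$ with a fixed surjection $W\to\F_q^2$. If $\dim\xi Z'\le1$, then one of $q+1$ uniformly random non-zero functionals vanishes on $Z'$. Therefore
\begin{equation}\label{eq:step}
\sum_{\dim W\le1}\|f_W^Z-f_W^{Z'}\|^2\le2\Pr\big(\xi Z'\ne\xi Z,\ \dim\xi Z'\le1\big)\le2(q+1)q^{-s}.
\end{equation}

Let $h\in G_T$. Choose $Z'\le Z$ of dimension $s$, and put $Z''=hZ\cap Z'^\perp$, which has dimension at least $s$. The space $Z'+Z''$ is isotropic, so it lies in a Lagrangian $Z_1$ of $V_T$. Applying \eqref{eq:step} four times along the chain $Z\ge Z'\le Z_1\ge Z''\le hZ$, and using (b), we get
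\[
\sum_{\dim W\le1}\|hf_W-f_W\|^2\le32(q+1)q^{-s}.
\]
Averaging over $h$ bounds $\sum_{\dim W\le1}\|Q_Tf_W\|^2$, by \eqref{eq:disp}. Each $f_W$ is fixed by the $E_{z,u}$ with $z\in Z$ and $u\in V_{T^c}\cap W^\perp$, so Lemma \ref{lem:kazhdan} completes the proof.
\end{proof}

\begin{cor}\label{cor:angle}
\begin{enumerate}
\item For $f$ and $Z$ as above and $A\subseteq T^c$, we have $\|f[\W_A=0]-P_{T\cup A}f\|^2\le\varepsilon_t\|f\|^2$.
\item If $|A\cap A'|=t\ge1$, then $\|P_AP_{A'}-P_{A\cup A'}\|\le2\sqrt{\varepsilon_t}$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), apply the proposition to the group $G_{T\cup A}$, keep the term $W=0$, and use (c). For (2), put $T=A\cap A'$ and let $f$ be $G_{A'}$-fixed. By (c), $\W_{A'\setminus T}=0$ surely, so $f[\W_{A\setminus T}=0]=f[\W_{(A\cup A')\setminus T}=0]$. By (1), this vector is within $\sqrt{\varepsilon_t}\|f\|$ of both $P_Af$ and $P_{A\cup A'}f$.
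\end{proof}

\section{Making a vector invariant on many sites}\label{sec:contract}

This section proves the following statement. It holds in every representation of $G$.

\begin{prop}\label{prop:round}
Fix $q$, $b$, $m\ge2$ and $\eta>0$, and let $n$ be large in terms of these. Let $\Gamma$ have rank at most $b$ and $\gamma_q(\Gamma)>0$. For every unit vector $f$ with $\En(f)\le2\gamma_q(\Gamma)$ there is $Y\subseteq[n]$ with
\[
|Y|\ge m,\qquad\|Q_Yf\|^2\le\eta,\qquad\En(P_Yf)\le(1+\eta)\En(f).
\]
\end{prop}

\subsection{An inequality on trees}

\begin{lemma}\label{lem:tree}
There is $C_0=C_0(q)$ such that, for every tree $\mathcal T$ on a set $Y$ of at least two sites and every vector $f$,
\[
\|Q_Yf\|^2\le C_0\sum_{e\in\mathcal T}\|Q_ef\|^2 .
\]
\end{lemma}
\begin{proof}
We may take $Y=[n]$. Denote the sum by $\Sigma$, and fix a root $x$. Since $\|Q_xf\|^2\le\Sigma$ and $P_x$ commutes with every $Q_e$, we may assume that $f$ is $G_x$-fixed.

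Apply \S\ref{sec:subspace} with $T=\{x\}$ and $Z=\langle z\rangle$. Identify $\xi$ with the vector $\xi z\in V_{T^c}$, and put $g(\xi)=\|f_\xi\|$. For an edge $e\not\ni x$, fact (a) gives $\|hg-g\|\le\|hf-f\|$ for $h\in G_e$, so $\|Q_eg\|\le\|Q_ef\|$. For an edge $e=\{x,y\}$, fact (c) gives $\sum_{\xi_y\ne0}g(\xi)^2\le\|Q_ef\|^2$.

Order the sites so that parents precede children. For $\xi\ne0$, let $y$ be the first site in its support and $p$ the parent of $y$. The $\xi$ with $p=x$ contribute at most $\Sigma$ to $\sum_{\xi\neq0}g(\xi)^2$. If $p\ne x$, then $\xi_p=0$ and
\[
g(\xi)^2\le\frac2{q^2-1}\sum_{0\ne u\in V_p}\Big(g(\xi+u)^2+\big(g(\xi)-g(\xi+u)\big)^2\Big).
\]
The map $(\xi,u)\mapsto\xi+u$ is injective, because $p$ is the first site in the support of $\xi+u$. Moreover, $\xi$ and $\xi+u$ lie in the same orbit of $G_{\{p,y\}}$, which has fewer than $q^4$ elements. Summing over $\xi$ gives
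\[
\sum_{\xi\ne0}g(\xi)^2\le\frac23\sum_{\xi\ne0}g(\xi)^2+C\Sigma .
\]
Thus $\|f-f_0\|^2\le3C\Sigma$. Finally, Lemma \ref{lem:kazhdan} gives $\|Q_Yf_0\|\le24\|Q_xf_0\|\le24\|f-f_0\|$.
\end{proof}

\subsection{A lemma on weighted graphs}

Let each pair in $[n]$ carry a weight $a_{xy}\ge0$ and a length $r_{xy}\ge0$. Let $a(\partial Y)$ be the total weight of the pairs with exactly one end in $Y$, and let $\kappa$ be its minimum over $\emptyset\ne Y\subsetneq[n]$. Let $s(Y)$ be the least length of a tree, in the complete graph on $[n]$, whose vertex set contains $Y$. Put $M(Y)=\sum_{\{x,y\}\subseteq Y}a_{xy}r_{xy}$ and $M=M([n])$.

\begin{lemma}\label{lem:graph}
Fix $m\ge2$ and $0<\varepsilon<1$, and let $n$ be large in terms of these. If $\kappa>0$, there is $Y\subseteq[n]$ with $|Y|\ge m$ and
\[
\max\big(\kappa,a(\partial Y)\big)\,s(Y)\le\varepsilon M.
\]
\end{lemma}
\begin{proof}
Call $X$ \emph{$\theta$-connected} if every partition of $X$ into two non-empty parts is crossed by weight at least $\theta$. For such $X$ and $\emptyset\ne X'\subseteq X$, we claim that
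\begin{equation}\label{eq:mst}
s(X)\le s(X')+\tfrac2\theta\big(M(X)-M(X')\big).
\end{equation}
To see this, contract $X'$ to a point, and let $k(r)$ be the number of components formed by the edges of length at most $r$. A shortest spanning tree has length $\int_0^\infty(k(r)-1)\,dr$. If $k(r)\ge2$, the edges longer than $r$ have total weight at least $k(r)\theta/2$. Integration gives \eqref{eq:mst}. Taking $X'$ to be a point gives $s(X)\le2M(X)/\theta$.

Choose integers $p\ge480m^2/\varepsilon$ and $J\ge8p/\varepsilon$, and assume $n\ge mp^J$. Put $\theta_j=2^j\kappa$ and $Y_0=[n]$. Given a $\theta_j$-connected set $Y_j$, split it repeatedly along cuts of weight less than $\theta_{j+1}$, until all pieces are $\theta_{j+1}$-connected. Let $p_j$ be the number of pieces, and let $Y_{j+1}$ be a largest one. The weight between different pieces is at most $p_j\theta_{j+1}$. So, as long as $p_i<p$ for all $i<j$,
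\[
|Y_j|\ge n/p^j\qquad\text{and}\qquad a(\partial Y_j)\le2p\theta_j .
\]

\emph{Case 1: $p_i<p$ for all $i<J$.} Put $M_i=M(Y_i)-M(Y_{i+1})$ for $i<J$, and $M_J=M(Y_J)$. By \eqref{eq:mst}, $\theta_js(Y_j)\le2\sum_{i=j}^J2^{j-i}M_i$. Hence $\sum_{j=0}^J\theta_js(Y_j)\le4M$, and some $j$ has $\theta_js(Y_j)\le4M/J$. The set $Y=Y_j$ works, since $8p/J\le\varepsilon$.

\emph{Case 2: there is a first $j<J$ with $p_j\ge p$.} The pieces $X$ of $Y_j$ satisfy
\[
\sum_Xa(\partial X)\le6p_j\theta_j,\qquad\sum_Xs(X)\le M/\theta_j .
\]
So at least half of them have both $a(\partial X)\le24\theta_j$ and $s(X)\le4M/(p_j\theta_j)$. Mark one vertex in each such piece.

There is a closed walk through all of $Y_j$ of length $2s(Y_j)\le4M/\theta_j$. Order the marked vertices by first visit, and group them into runs of $m$. There are at least $p_j/(4m)$ complete runs. One of them is therefore covered by a segment of the walk of length at most $16mM/(p_j\theta_j)$. Let $Y$ be the union of the corresponding $m$ pieces. Then $s(Y)\le20mM/(p\theta_j)$ and $\max(\kappa,a(\partial Y))\le24m\theta_j$, so $Y$ works.
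\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:round}]
Put $a_{xy}=\sum_{B\ni x,y}w_B$ and $r_{xy}=\|Q_{\{x,y\}}f\|^2$. Then $M\le b^2\En(f)$ and $a(\partial Y)\ge\cut(Y)$. Lemma \ref{lem:gamma} gives $\kappa\ge\frac34\gamma_q$, and Lemma \ref{lem:tree} gives $\|Q_Yf\|^2\le C_0s(Y)$. The set $Y$ from Lemma \ref{lem:graph} therefore satisfies
\[
\|Q_Yf\|^2\le3C_0b^2\varepsilon,\qquad\cut(Y)\|Q_Yf\|^2\le C_0b^2\varepsilon\,\En(f).
\]
If $B\subseteq Y$ or $B\cap Y=\emptyset$, then $\|Q_BP_Yf\|\le\|Q_Bf\|$. For all other $B$ we have $\|Q_BP_Yf\|\le\|Q_Bf\|+\|Q_Yf\|$. Hence
\[
\En(P_Yf)^{1/2}\le\En(f)^{1/2}+\cut(Y)^{1/2}\|Q_Yf\|,
\]
and it suffices to take $\varepsilon$ small.
\end{proof}

\section{The symplectic case}\label{sec:Sp}

Let $f$ be $G_T$-fixed, and let $Z$ be a Lagrangian of $V_T$. Define $g\ge0$ on $V\setminus\{0\}$ by
\begin{equation}\label{eq:g}
g(v)^2=\sum_{W\ni v,\ \dim W\ge2}\frac{\|f_W\|^2}{|W|-1}.
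\end{equation}
Then $g$ is supported on $V_{T^c}$, and $\|g\|=\|f[\dim\W\ge2]\|$.

\begin{prop}\label{prop:gain}
Put $c_0=q^{-2b}/(16(q+1))$. If $B\cap T=\emptyset$ and $|B|\le b$, then
\[
\|Q_Bg\|^2\le(1-c_0)\|Q_Bf\|^2 .
\]
\end{prop}
\begin{proof}
Put $f^+=f[\dim\W\ge2]$. By (a), $\|Q_Bf^+\|\le\|Q_Bf\|$. Define a vector-valued function on $V\setminus\{0\}$ by
\[
\Phi(v)=\sum_{W\ni v}(|W|-1)^{-1/2}f^+_W,
\]
so that $g(v)=\|\Phi(v)\|$. With the action $(h\Phi)(v)=h\Phi(h^{-1}v)$, the map $f^+\mapsto\Phi$ is an isometry that commutes with $G_B$. In particular, $\|Q_B\Phi\|=\|Q_Bf^+\|$.

Fix $v$, let $\mathcal O$ be its $G_B$-orbit, and put $x_h=h\Phi(h^{-1}v)$. For independent uniform $h,h'\in G_B$,
\[
(P_Bg)(v)^2-\|(P_B\Phi)(v)\|^2=\E\big[\|x_h\|\,\|x_{h'}\|-\mathrm{Re}\langle x_h,x_{h'}\rangle\big].
\]
The integrand is non-negative. For $u\in\mathcal O$, the event $h^{-1}v=h'^{-1}v=u$ has probability $|\mathcal O|^{-2}$. On this event $h^{-1}h'$ is uniform in the stabilizer $H_u$ of $u$ in $G_B$, so the conditional mean of the integrand is $\|Q_{H_u}\Phi(u)\|^2$. Summing over $v$, and using $|\mathcal O|\le q^{2b}$ and $\|g\|=\|\Phi\|$, we obtain
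\begin{equation}\label{eq:defect}
\|Q_Bf^+\|^2-\|Q_Bg\|^2\ge q^{-2b}D,\qquad D=\sum_u\|Q_{H_u}\Phi(u)\|^2 .
\end{equation}

Let $\tau\in G_B$ be a transvection. It fixes a hyperplane, and hence a fraction at least $1/(q+1)$ of the non-zero vectors in every $W$ with $\dim W\ge2$. Consequently
\[
\frac{\|\tau f^+-f^+\|^2}{q+1}\le\sum_{u\colon\tau u=u}\ \sum_{W\ni u}\frac{\|(\tau f^+-f^+)_W\|^2}{|W|-1}=\sum_{u\colon\tau u=u}\|\tau\Phi(u)-\Phi(u)\|^2\le4D.
\]
Lemma \ref{lem:class}, applied to $G_B$, gives $\|Q_Bf^+\|^2\le16(q+1)D$. Substituting this in \eqref{eq:defect} proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Sp}]
Write $\gamma=\gamma_q(\Gamma)$ and $\lambda=\lmin(\Gamma,\rho)$. We may assume that $\gamma>0$ and $\lambda\le2\gamma$. Let $t\le m$ and $\eta$ be parameters. Applying Proposition \ref{prop:round} to a unit eigenvector, we obtain a set $Y$ with $|Y|\ge m$ and a $G_Y$-fixed vector $f$ with
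\[
\|f\|^2\ge1-\eta,\qquad\En(f)\le(1+\eta)\lambda .
\]
A random $t$-element subset of $Y$ meets a given hyperedge with probability at most $bt/m$. So we can choose $T\subseteq Y$ of size $t$ with
\[
\sum_{B\cap T\ne\emptyset}w_B\|Q_Bf\|^2\le\frac{bt}m\En(f).
\]
Define $g$ by \eqref{eq:g}. Since $\rho$ is not small, Proposition \ref{prop:rank} gives $\|g\|^2\ge(1-\varepsilon_t)(1-\eta)$.

Suppose that $B$ meets $T$ and $|B|\le b$. The vectors $v$ with $v_B=0$ are fixed by $G_B$, so
\[
\|Q_Bg\|^2\le\sum_{v_B\ne0}g(v)^2\le\|f[\W_{B\setminus T}\ne0]\|^2\le\|Q_{T\cup B}f\|^2\le C_0b\,\|Q_Bf\|^2 .
\]
The last step is Lemma \ref{lem:tree}, for a tree on $T\cup B$ each of whose edges lies in $T$ or in $B$. Together with Proposition \ref{prop:gain}, this gives
\[
\En(g)\le\big(1-c_0+C_0b^2t/m\big)\En(f).
\]
On the other hand, the support of $g$ has density at most $q^{-2t}$ in $V\setminus\{0\}$. So $\En(g)\ge\gamma(1-q^{-2t})\|g\|^2$, by Lemma \ref{lem:gamma}. Altogether,
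\[
(1-q^{-2t})(1-\varepsilon_t)(1-\eta)\,\gamma\le\big(1-c_0+C_0b^2t/m\big)(1+\eta)\,\lambda .
\]
Choose $t$ large, then $m$ large and $\eta$ small, all in terms of $q$ and $b$. We get $\lambda\ge(1+c_0/2)\gamma$, as required. The small irreps are covered by Lemma \ref{lem:gamma}.
\end{proof}

\section{The unitary case}\label{sec:U}

From now on $q=2$, and scalars act trivially in all representations of $\U(N)$ that we consider. Let $\Cl_B\le\U_B$ be the Clifford group of $B$, that is, the normalizer of its Pauli group. Its quotient by the Pauli operators and the scalars is $G_B$.

In a representation of $\U(N)$, we now let $P_B$ be the projection onto the $\Cl_B$-fixed vectors, so $\hat P_B\le P_B$. The vectors fixed by all Pauli operators form a representation of $G$, in which $P_B$ has its earlier meaning. This space contains the local vectors. Within it, let $\Pi$ be the projection onto the isotypic components that are \emph{not} small.

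We write $\sigma^1_y,\sigma^2_y,\sigma^3_y$ for the Pauli matrices at the site $y$, and $z_y\in V_y$ for the label of $\sigma^3_y$.

\subsection{Clifford invariance and unitary invariance}

\begin{theorem}[{Baer--Haah \cite[Thm.~1.3(1)]{BH}}]\label{thm:BH}
Let $\sigma$ be a uniformly random non-identity Pauli string on $m$ qubits, and let $H_\sigma=\{\exp(i\theta\sigma):\theta\in\mathbb R\}$. Every vector $f$ in a finite-dimensional unitary representation of $\SU(2^m)$ satisfies
\[
\E_\sigma\|Q_{H_\sigma}f\|^2\ge\tfrac1{16}\|Q_{\SU(2^m)}f\|^2.
\]
\end{theorem}

The Clifford group is transitive on the non-identity Pauli strings. So if $f$ is $\Cl_J$-fixed and $x\in J$, then $\|\hat Q_Jf\|\le4\|\hat Q_xf\|$. For an arbitrary $f$, applying this to $P_Jf$ gives
\begin{equation}\label{eq:BH}
\|\hat Q_Jf\|\le5\|Q_Jf\|+4\|\hat Q_xf\|.
\end{equation}

\begin{lemma}\label{lem:nu}
For every local unit vector $f$ and every non-empty $J\subseteq[n]$,
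\[
\|P_Jf-\hat P_Jf\|\le C/|J|.
\]
\end{lemma}
\begin{proof}
Put $m=|J|$, which we may assume is large, and put $f'=P_Jf-\hat P_Jf$. By \eqref{eq:BH}, $\|\hat Q_xf'\|^2\ge\|f'\|^2/16$ for each $x\in J$. Hence $\|\sum_{x\in J}\hat Q_xf'\|\ge m\|f'\|/16$. The projections $\hat Q_x$ commute, so expanding the square gives
\[
\Big(\frac{m^2}{256}-m\Big)\|f'\|^2\le2\sum_{\{x,y\}\subseteq J}\|\hat Q_x\hat Q_yf'\|^2 .
\]
It remains to bound the sum by a constant. For $A=\{x,y\}$, put
\[
D_A=P_{J\setminus A}-P_{J\setminus x}-P_{J\setminus y}+P_J .
\]
The projection $\hat Q_x$ kills $f$ and commutes with $P_{J\setminus A}$ and $P_{J\setminus x}$, and likewise for $y$. So $\hat Q_x\hat Q_yf'=\hat Q_x\hat Q_yD_Af$.

By Corollary \ref{cor:angle}(2), on the Pauli-fixed vectors we have
\[
P_{J\setminus A}P_{J\setminus A'}=P_{J\setminus(A\cap A')}+O(2^{-m/4})\qquad(|A|,|A'|\le2).
\]
By inclusion--exclusion, $D_AD_{A'}=\mathbf 1_{A=A'}D_A+O(2^{-m/4})$ for any two pairs $A,A'$. Thus the self-adjoint operator $D=\sum_AD_A$ satisfies $\|D^2-D\|=O(1)$, and so $\|D\|=O(1)$. Finally,
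\[
\sum_A\|D_Af\|^2=\langle f,Df\rangle+O(m^22^{-m/4})=O(1).\qedhere
\]
\end{proof}

\subsection{A moment bound for spherical vectors}

Let $\Cas=\sum_{i,j}e_{ij}e_{ji}$ be the Casimir element of $\mathfrak{gl}_N$, where the $e_{ij}$ are the matrix units. On a balanced irrep $\rho_\mu$ it acts by the scalar
\[
\sum_i\mu_i(\mu_i+N+1-2i)=\sum_i\mu_i^2+2\sum_{j<N}(\mu_1+\cdots+\mu_j).
\]
If the degree is $k$, then $\mu_1+\cdots+\mu_j\ge\min(j,k,N-j)$. Therefore
\begin{equation}\label{eq:cas}
\Cas\ge6(N-5)\quad\text{on every balanced irrep of degree at least }3.
\end{equation}

Fix a site $y$, and put $L=N/2$. The centralizer of $\sigma^3_y$ is $K=\U(L)\times\U(L)$. For a unit vector $\zeta$, let $\pi_\ell$ be the squared norm of its spin-$\ell$ component under $\U_y$. We call $(\pi_\ell)_{\ell\ge0}$ its \textbf{spin distribution}.

\begin{lemma}\label{lem:moment}
Let $\zeta$ be a $K$-fixed unit vector in an irrep of $\U(N)$, $N\ge4$. Put $S=\ell(\ell+1)$, where $\ell$ is drawn from its spin distribution. Then
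\[
\E S=\Cas/N\qquad\text{and}\qquad\E[S(S-2)]\le4(\E S)^2 .
\]
\end{lemma}
\begin{proof}
Let $\mathfrak p\cong\Hom(\C^L,\C^L)$ be the lower-left block of $\mathfrak{gl}_N$. It is abelian, and irreducible under $K$. The lowering operator $J_-$ of $\U_y$ is the identity matrix in this block. Since $\zeta$ has weight zero,
\[
\E S=\|J_-\zeta\|^2,\qquad\E[S(S-2)]=\|J_-^2\zeta\|^2 .
\]
Let $A$ and $A'$ range over the matrix units of $\mathfrak p$, and let $\mathcal C=\sum_AA^*A$, computed in the representation. The commutation relations give
\[
2\mathcal C=\Cas-\Cas_K+L\sigma^3_y,
\]
where $\Cas_K\ge0$ is the Casimir element of $K$ and $\sigma^3_y$ acts as an element of the Lie algebra. So $\mathcal C\zeta=\beta\zeta$ with $\beta=\Cas/2$. Also $\mathcal C\le\beta$ on $\mathfrak p\zeta$, where $\sigma^3_y$ acts as $-2$. Hence
\[
\sum_A\|A\zeta\|^2=\beta,\qquad\sum_{A,A'}\|A'A\zeta\|^2\le\beta^2 .
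\]
By Schur's lemma, the first identity gives $\|J_-\zeta\|^2=L\cdot\beta/L^2=\Cas/N$.

The map $A'\otimes A\mapsto A'A\zeta$ is $K$-equivariant and factors through $\Sym^2\mathfrak p$. This space is the sum of the two inequivalent irreps $\Hom(\Sym^2\C^L,\Sym^2\C^L)$ and $\Hom(\wedge^2\C^L,\wedge^2\C^L)$. Their dimensions are $d_\pm^2$, where $d_\pm=L(L\pm1)/2$. The map multiplies squared norms on them by constants $\alpha_\pm\ge0$, and $\alpha_+d_+^2+\alpha_-d_-^2\le\beta^2$. The two components of $J_-\otimes J_-$ are identity matrices, of squared norms $d_\pm$. Thus
\[
\|J_-^2\zeta\|^2=\alpha_+d_++\alpha_-d_-\le\beta^2/d_-\le4(\beta/L)^2.\qedhere
\]
\end{proof}

\subsection{A criterion for degree at most two}

\begin{prop}\label{prop:rigid}
There are absolute constants $m$ and $\eta>0$ with the following property. Let $n>m$, and let $f$ be a local unit vector in an irrep $\rho$ of $\U(2^n)$. If $\|\Pi f\|\le\eta$, and $\|Q_Yf\|\le\eta$ for some set $Y$ of size $m$, then $\rho$ is balanced of degree at most $2$.
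\end{prop}

\begin{proof}
Since $f$ is fixed by the scalars, $\rho$ is balanced. We may assume that $\rho$ is non-trivial and that $Y=[m]$. Below, $o(1)$ denotes a quantity that tends to $0$ as $m\to\infty$ and $\eta\to0$, uniformly in everything else. A vector is \emph{almost fixed} by a set of unitaries if each of them moves it by $o(1)$, uniformly over the set.

\subsubsection*{Step I: Choosing a site}
For $m<y\le n$, put
\[
F_y=(P_{[y-1]}-P_{[y]})f,\qquad\hat F_y=(\hat P_{[y-1]}-\hat P_{[y]})f .
\]
The $\hat F_y$ are local. By Lemma \ref{lem:nu}, $\sum_y\|F_y-\hat F_y\|^2=O(1/m)$ and $\|P_{[n]}f\|=O(1/n)$. Hence $\sum_y\|F_y\|^2=1-o(1)$. Since $\Pi$ commutes with each $P_{[y]}$, we also have $\sum_y\|\Pi F_y\|^2\le\eta^2$.

So, for some $y$, the unit vector $F=F_y/\|F_y\|$ lies within $o(1)$ of a local vector and satisfies $\|\Pi F\|=o(1)$. It is fixed by the Pauli operators, by $G_{[y-1]}$ and by $G_y$, and $P_{[y]}F=0$.

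\subsubsection*{Step II: Choosing a Pauli string}
Apply \S\ref{sec:subspace} to $F$, with $T=[m-1]$ and $Z$ spanned by the $z_j$, $j\in T$. Let $x$ be the site $m$, and put $A=\{y+1,\ldots,n\}$. By (c), $\W$ vanishes on $[y-1]$ surely. By Corollary \ref{cor:angle}(1), $\Pr(\W_y=0)=o(1)$.

We also have $\Pr(\dim\W\ge2)=o(1)$. Indeed, the $G_T$-fixed functions in $\ell^2(V)$ are spanned by the point masses $\delta_v$ and the characters $\psi(\omega(v,\cdot))$, with $v\in V_{T^c}$. Each of these is fixed by $K_{\langle v\rangle}$, and so has $\W\le\langle v\rangle$ surely. Thus $F[\dim\W\ge2]=(\Pi F)[\dim\W\ge2]$.

For $u\in V_A$, put $F^u=F[\W_A=\langle u\rangle]$. What we have shown gives
\[
\sum_u\Big\|F^u-\sum_{0\ne a\in V_y}F_{\langle a+u\rangle}\Big\|^2=o(1),\qquad\sum_u\|F^u\|^2=1-o(1).
\]
The $F^u$ are obtained from $F$ by mutually orthogonal projections built from $\Cl_{T\cup A}$. These commute with $\U_x$ and $\U_y$, so $\sum_u(\|\hat Q_xF^u\|^2+\|\hat Q_yF^u\|^2)=o(1)$. By Proposition \ref{prop:rank}, $\sum_{u,a}\|Q_{K_{\langle a+u\rangle}}F_{\langle a+u\rangle}\|^2=o(1)$. Choose $u$ for which all these error terms are $o(\|F^u\|^2)$. Put $v=z_y+u$, and let $\zeta$ be the unit vector in the direction of $F_{\langle v\rangle}$.

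Let $r\in\Cl_y$ permute $\sigma^1_y,\sigma^2_y,\sigma^3_y$ cyclically. It fixes $F$, so by (a) it permutes the three vectors $F_{\langle a+u\rangle}$. We conclude:
\begin{itemize}
\item the vectors $\zeta,r\zeta,r^2\zeta$ are orthonormal;
\item their sum is almost fixed by $\U_x$ and by $\U_y$;
\item $\zeta$ is Pauli-fixed, and is almost fixed by $K_{\langle v\rangle}$.
\end{itemize}
The controlled-$\sigma^3$ gate on a pair $\{j,y\}$, $j\in T$, lifts $E_{z_j,z_y}$. Averaging over the group generated by these gates fixes $\zeta$ and kills $r\zeta$ and $r^2\zeta$. This average commutes with $\U_x$ and with every $\exp(i\theta\sigma^3_y)$. Hence $\zeta$ itself is almost fixed by $\U_x$ and by all the $\exp(i\theta\sigma^3_y)$.

\subsubsection*{Step III: The spin distribution}
This step is the computation behind Gleason's theorem \cite{Gle}. Let $\pi$ be the spin distribution of $\zeta$, and let $p_\ell$ be the Legendre polynomials. The vector $\zeta$ is within $o(1)$ of a vector of weight zero. So if $h\in\U_y$ moves the third coordinate axis by an angle $\theta$, then
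\[
\langle\zeta,h\zeta\rangle=\sum_\ell\pi_\ell\,p_\ell(\cos\theta)+o(1).
\]
The same formula holds for $\hat Q_y\zeta$, with the term $\ell=0$ omitted. For $h=r$ the angle is a right angle. Therefore
\[
o(1)=\|\hat Q_y(\zeta+r\zeta+r^2\zeta)\|^2=3\sum_{\ell\ge1}\pi_\ell\big(1+2p_\ell(0)\big)+o(1).
\]
Now $p_2(0)=-1/2$, and $|p_\ell(0)|\le3/8$ for every other $\ell\ge1$. So $\pi_0+\pi_2=1-o(1)$. From $\langle\zeta,r\zeta\rangle=0$ we then get $\pi_0=\frac13+o(1)$ and $\pi_2=\frac23+o(1)$. Thus, uniformly in $\theta$,
\begin{equation}\label{eq:cos}
\langle\zeta,\exp(i\theta\sigma^1_y/2)\zeta\rangle=\cos^2\theta+o(1).
\end{equation}

\subsubsection*{Step IV: Passing to a $K$-fixed vector}
By Witt's theorem, some element of $\Cl_{A\cup\{y\}}$ takes the label $v$ to $z_y$ and commutes with $\sigma^1_y$. Replace $\zeta$ by its image. Then \eqref{eq:cos} still holds. Moreover, $\zeta$ is almost fixed by $\U_x$ and by every Clifford unitary that commutes with $\sigma^3_y$. We claim that it is almost fixed by $K=\U(L)\times\U(L)$.

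By \eqref{eq:BH} with $J=[n]\setminus\{y\}$, it is almost fixed by all $\diag(h,h)$, $h\in\U(L)$. It is also almost fixed by the Clifford gate $\diag(I,\sigma^1_x)$, and hence by all $\diag(I,h^{-1}\sigma^1_xh\sigma^1_x)$. Up to conjugation, the matrices $h^{-1}\sigma^1_xh\sigma^1_x$ include every unitary whose eigenvalues come in conjugate pairs. Every element of $\SU(L)$ is a product of two such unitaries. Indeed, if $b_j$ is the product of its first $j$ eigenvalues, then it is conjugate to
\[
\diag(b_1,\bar b_1,b_3,\bar b_3,\ldots,b_{L-1},\bar b_{L-1})\cdot\diag(1,b_2,\bar b_2,\ldots,b_{L-2},\bar b_{L-2},1).
\]
So $\zeta$ is almost fixed by all $\diag(h_1,h_2)$ with $\det h_1=\det h_2$.

Every element of $K$ is such a matrix times $\exp(i\theta\sigma^3_y)$, with $|\theta|\le\pi/L$. By \eqref{eq:cos}, rotations by angles $o(1)$ about the first axis almost fix $\zeta$. The same holds for the second axis, by conjugation with the Clifford gate $\exp(i\pi\sigma^3_y/4)$. A rotation by a small angle $\theta$ about the third axis is a product of boundedly many rotations by angles $O(\sqrt{|\theta|})$ about the first two: take a commutator, and correct its axis by conjugation. Since $L\to\infty$, the claim follows.

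\subsubsection*{Step V: Conclusion}
By \eqref{eq:disp}, $\zeta$ lies within $o(1)$ of a $K$-fixed unit vector, which also satisfies \eqref{eq:cos}. By the orthogonality of the Legendre polynomials, the spin distribution of this vector has $\pi_0=\frac13+o(1)$ and $\pi_2=\frac23+o(1)$. Lemma \ref{lem:moment} gives $\E S^2\le(1+2\E S)^2$. By the Cauchy--Schwarz inequality,
\[
\E S\le6\pi_2+\sqrt{(1-\pi_0-\pi_2)\,\E S^2}\le4+o(1)\,(1+\E S).
\]
Hence $\Cas=N\,\E S\le(4+o(1))N$. By \eqref{eq:cas}, the degree of $\rho$ is at most $2$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:U}}

\begin{proof}
Put $\gamma=\gamma_2(\Gamma)$. By Proposition \ref{prop:second}, it suffices to show that $\lmin(\Gamma,\rho)\ge(1+c)\gamma$ for every non-trivial irrep $\rho$ other than $\rtwo$ and $\rone$. We may assume $\gamma>0$. Let $c_1=4^{-b}/96$ be the constant in Theorem \ref{thm:Sp} for $q=2$. Let $m$ and $\eta\le1$ be as in Proposition \ref{prop:rigid}, and put $c=c_1\eta^2/2$.

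Suppose that $f$ is a unit eigenvector in such an irrep $\rho$, with eigenvalue $\lambda<(1+c)\gamma$. By Lemmas \ref{lem:local} and \ref{lem:gamma}, $f$ is local. So $\rho$ is balanced, and by \eqref{eq:two} its degree is at least $3$.

Since $\hat P_B\le P_B$, we have $\En(f)\le\lambda$. Decompose $f$ into its $G$-isotypic components. Lemma \ref{lem:gamma} and Theorem \ref{thm:Sp} give
\[
(1+c)\gamma>\En(f)\ge\gamma\big(1-\|P_{[n]}f\|^2\big)+c_1\gamma\|\Pi f\|^2 .
\]
By Lemma \ref{lem:nu}, $\|P_{[n]}f\|\le C/n$. Hence $\|\Pi f\|\le\eta$ when $n$ is large. For large $n$, Proposition \ref{prop:round} also provides a set $Y$ with $\|Q_Yf\|\le\eta$ and $|Y|\ge m$, and we may shrink it to size $m$. Proposition \ref{prop:rigid} now says that $\rho$ has degree at most $2$, a contradiction.
\end{proof}

\section{Open problems}

\paragraph{The threshold.} Our value of $n_0$ is effective but very large, mainly because of Lemma \ref{lem:graph}. For $b=2$, what is the smallest $n_0$ for which the equality in Theorem \ref{thm:U} holds? Does the equality in Theorem \ref{thm:Sp} hold for every $n$?

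\paragraph{Large gates.} The gain in Proposition \ref{prop:gain} is of order $q^{-2b}$, and it must exceed errors that tend to zero slowly with $n$. Do the two equalities persist for hypergraphs of unbounded rank?

\paragraph{Other local dimensions.} Grouping qubits extends Theorem \ref{thm:U} to sites whose dimension is a fixed power of $2$. For odd prime powers, Theorem \ref{thm:Sp} is available, but analogs of Theorem \ref{thm:BH} and Proposition \ref{prop:rigid} are needed. For other dimensions a new idea seems to be required.

\paragraph{Other groups.} In $\mathrm{GL}_n(\F_q)$, the construction of \S\ref{sec:subspace} produces a subspace of vectors and a subspace of covectors. The proof of Proposition \ref{prop:gain} gives no gain when both are lines. Is Theorem \ref{thm:Sp} nevertheless true in these groups?

\begin{thebibliography}{CHH+25}
\bibitem[AP26]{AP} G.~Alon and D.~Puder. Aldous-type spectral gaps in unitary groups. arXiv:2603.00353, 2026.
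\bibitem[BH26]{BH} T.~Baer and J.~Haah. Random unitary circuits with constant spectral gap. arXiv:2607.20919, 2026.
\bibitem[BHH16]{BHH} F.~Brand\~ao, A.~Harrow and M.~Horodecki. Local random quantum circuits are approximate polynomial-designs. \emph{Comm. Math. Phys.} 346, 2016.
\bibitem[BK96]{BK} A.~Bencz\'ur and D.~Karger. Approximating $s$-$t$ minimum cuts in $\tilde O(n^2)$ time. \emph{Proc. 28th STOC}, 1996.
\bibitem[BV10]{BV} W.~Brown and L.~Viola. Convergence rates for arbitrary statistical moments of random quantum circuits. \emph{Phys. Rev. Lett.} 104, 2010.
\bibitem[CHH+25]{CHH} C.-F.~Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger and X.~Tan. Incompressibility and spectral gaps of random circuits. \emph{Proc. 66th FOCS}, 2025; arXiv:2406.07478.
\bibitem[CLR10]{CLR} P.~Caputo, T.~Liggett and T.~Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23, 2010.
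\bibitem[CQS26]{CQS} P.~Caputo, M.~Quattropani and F.~Sau. Aldous' spectral gap phenomena in stochastic exchange models. arXiv:2609.10450, 2026.
\bibitem[DF26]{DF} Z.~Dong and X.~Fan. Spectral gaps and slow modes of Pauli rotations and random quantum circuits. arXiv:2609.40164, 2026.
\bibitem[GH17]{GH} S.~Gurevich and R.~Howe. Small representations of finite classical groups. \emph{Progr. Math.} 323, 2017.
\bibitem[Gle57]{Gle} A.~Gleason. Measures on the closed subspaces of a Hilbert space. \emph{J. Math. Mech.} 6, 1957.
\bibitem[Glu95]{Glu} D.~Gluck. Sharper character value estimates for groups of Lie type. \emph{J. Algebra} 174, 1995.
\bibitem[Haf22]{Haf} J.~Haferkamp. Random quantum circuits are approximate unitary $t$-designs in depth $O(nt^{5+o(1)})$. \emph{Quantum} 6, 2022.
\bibitem[HH21]{HH} J.~Haferkamp and N.~Hunter-Jones. Improved spectral gaps for random quantum circuits: large local dimensions and all-to-all interactions. \emph{Phys. Rev. A} 104, 2021.
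\bibitem[HL09]{HL} A.~Harrow and R.~Low. Random quantum circuits are approximate 2-designs. \emph{Comm. Math. Phys.} 291, 2009.
\bibitem[Kas05]{Kas} M.~Kassabov. Kazhdan constants for $\mathrm{SL}_n(\mathbb Z)$. \emph{Internat. J. Algebra Comput.} 15, 2005.
\bibitem[LP26]{LP} N.~Levhari and D.~Puder. Aldous-type spectral gaps in generalized symmetric groups. arXiv:2605.22101, 2026.
\bibitem[MH23]{MH} S.~Mittal and N.~Hunter-Jones. Local random quantum circuits form approximate designs on arbitrary architectures. arXiv:2310.19355, 2023.
\bibitem[ODP07]{ODP} R.~Oliveira, O.~Dahlsten and M.~Plenio. Generic entanglement can be generated efficiently. \emph{Phys. Rev. Lett.} 98, 2007.
\bibitem[Sha99]{Sha} Y.~Shalom. Bounded generation and Kazhdan's property (T). \emph{Publ. Math. IH\'ES} 90, 1999.
\bibitem[\v Zni08]{Zn} M.~\v Znidari\v c. Exact convergence times for generation of random bipartite entanglement. \emph{Phys. Rev. A} 78, 2008.
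\end{thebibliography}
\end{document}
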